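# Blow-up Rate and Optimal Liouville Theorem for Semilinear Multi-Term Time-Fractional Diffusion Equations with Variable Coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of a multi-term time-fractional diffusion equation with the source $u^p$. The Caputo derivatives have variable coefficients, and the elliptic operator need not be symmetric. For every Sobolev subcritical $p$ and every bounded $C^2$ domain, we show that global solutions are bounded. All other solutions blow up at the exact rate $(T-t)^{-\alpha_1/(p-1)}$, where $\alpha_1$ is the highest order of differentiation. The key is a Liouville theorem for bounded entire solutions, proved up to the optimal exponent for all orders of differentiation in $(0,1]$ in time and $(0,2]$ in space. No monotonicity formula is used. Instead, we turn the stationary Liouville theorem into an integral inequality and combine it with the dissipation produced by the memory.

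**Keywords** Multi-term time-fractional diffusion equation, Blow-up rate, A priori estimate, Liouville theorem, Fractional Laplacian

## 1 Introduction

Let $\Omega\subset\mathbb R^d$ be a bounded domain of class $C^2$, and fix $p>1$ and $1>\alpha_1>\cdots>\alpha_m>0$. We consider nonnegative solutions of

$$
\begin{cases}
\displaystyle\sum_{j=1}^m q_j(x)\,\partial_t^{\alpha_j}u=Lu+u^p&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=a&\text{in }\Omega .
\end{cases}\tag{1.1}
$$

Here $L$ is a uniformly elliptic operator of second order, $q_1>0$ and $q_j\ge0$. The Caputo derivative is

$$
\partial_t^\alpha u=\frac{d}{dt}J^{1-\alpha}(u-u(0)),\qquad J^\beta g(t)=\frac1{\Gamma(\beta)}\int_0^t(t-s)^{\beta-1}g(s)\,ds .
$$

The linear theory for $m=1$ is developed in Sakamoto & Yamamoto [20]. Li, Liu & Yamamoto [14] extended it to several terms with constant coefficients and found that solutions decay like $t^{-\alpha_m}$. They proposed non-symmetric equations with variable coefficients as the more realistic model, and such equations were studied in Li, Huang & Yamamoto [13]. Once a reaction term is present, the matching question is how fast solutions can grow, and which order decides this.

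For the classical equation $u_t=\Delta u+u^p$, the answer is known when $p<(d+2)/(d-2)_+$. Giga [9] bounded global solutions, and Giga & Kohn [10] obtained the blow-up rate $(T-t)^{-1/(p-1)}$ in convex domains. Poláčik, Quittner & Souplet [16] reduced such estimates in general domains to a Liouville theorem for entire solutions. Bidaut-Véron [2] had proved that theorem for $p<d(d+2)/(d-1)^2$, and Quittner [17] reached the full subcritical range.

Both [10] and [17] rest on the monotonicity of a Gaussian-weighted energy in similarity variables. We know of no such quantity for the Caputo derivative. The same obstacle arises for the fractional Laplacian; see Deng et al. [5] for the half-Laplacian.

For time-fractional equations, criteria for blow-up and global existence are given in Zhang & Sun [23], Vergara & Zacher [22], Floridia, Liu & Yamamoto [6] and Cortázar, Quirós & Wolanski [3]. Blow-up rates for scalar Volterra equations go back to Roberts & Olmstead [19]. To our knowledge, the blow-up rate of general solutions of (1.1) in the subcritical range was unknown even for $m=1$ and $L=\Delta$, and so was the corresponding Liouville theorem.

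This paper settles both questions. We show that an integral of $u^\gamma$ is controlled by the dissipation of energy, while the dissipation is controlled by an integral of a smaller power of $u$. This scheme is that of [2], where the first step comes from the differential identities of Gidas & Spruck [7] and restricts $p$. Our first new ingredient is a derivation of that step from the stationary Liouville theorem alone, which removes the restriction. The second is an estimate of the energy flux. It is needed because the memory dissipates only $(1+\alpha)/2$ time derivatives, whereas the flux contains a full one.

Section 2 states the results. In Section 3 we prove the elliptic inequality (Subsection 3.1), the Liouville theorem (Subsection 3.2) and the estimates for (1.1) (Subsection 3.3). Section 4 contains concluding remarks.

## 2 Main Results

Let $X=C(\overline\Omega)$ with the maximum norm $\|\cdot\|$, and let $X_0$ be the subspace of functions vanishing on $\partial\Omega$. We set

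$$
Lv=\operatorname{div}(D(x)\nabla v)+B(x)\cdot\nabla v+c(x)v,\qquad
\mathcal D(L)=\Big\{v\in X_0\cap\bigcap_{r<\infty}W^{2,r}(\Omega);\ Lv\in X\Big\}.
$$

We assume that $D\in C^1(\overline\Omega)$ is a symmetric positive definite matrix and that $B,c,q_j$ are continuous on $\overline\Omega$. Moreover, $q_1>0$ and $q_j\ge0$ on $\overline\Omega$. No sign condition is imposed on $c$.

For $0\le a\in X_0$, a *solution* of (1.1) is a nonnegative $u\in C([0,T);X_0)$ such that $\int_0^tu\,ds\in\mathcal D(L)$ and

$$
\sum_{j=1}^mq_jJ^{1-\alpha_j}(u-a)(t)=L\int_0^tu\,ds+\int_0^tu^p\,ds,\qquad0\le t<T.\tag{2.1}
$$

There is a unique solution with a maximal existence time $T=T(a)\in(0,\infty]$, and it is unbounded if $T<\infty$ (see Subsection 3.3). For $0<\sigma\le1$ we write

$$
p_S(\sigma)=\frac{d+2\sigma}{d-2\sigma}\quad\text{if }d>2\sigma,\qquad p_S(\sigma)=\infty\quad\text{otherwise}.
$$

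**Theorem 2.1** *Let $1<p<p_S(1)$ and $\beta=\alpha_1/(p-1)$. There is a constant $C>0$, depending only on $\Omega,L,p,\alpha_j,q_j$, such that the following holds for every $0\le a\in X_0$, with $T=T(a)$.*

*(a) We have*

$$
\|u(t)\|\le C\left(1+\|a\|+(T-t)^{-\beta}\right),\qquad0\le t<T,\tag{2.2}
$$

*where the last term is zero if $T=\infty$.*

*(b) If $T<\infty$, then*

$$
C^{-1}\le\liminf_{t\to T}(T-t)^\beta\|u(t)\|\le\limsup_{t\to T}(T-t)^\beta\|u(t)\|\le C.\tag{2.3}
$$

**Corollary 2.2** *Let $1<p<p_S(1)$.*

*(a) The map $a\mapsto T(a)\in(0,\infty]$ is continuous on the nonnegative cone of $X_0$.*

*(b) For $0\le\phi\in X_0$ with $\phi\ne0$, there is $\lambda^*\in[0,\infty)$ with the following property. The solution with $a=\lambda\phi$ is global and bounded for $0\le\lambda\le\lambda^*$, and it blows up at the rate (2.3) for $\lambda>\lambda^*$.*

**Remark 2.1** In [14], the decay is determined by the lowest order $\alpha_m$. By Theorem 2.1, the blow-up exponent is determined by the highest order $\alpha_1$. The other orders, the convection and the shape of $\Omega$ affect only the constant.

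Rescaling (1.1) near a large value of $u$ leads to an equation on the whole time axis. Put $\delta_hu(t)=u(t)-u(t-h)$ and

$$
\mathbb D^\alpha u=c_\alpha\int_0^\infty\frac{\delta_hu}{h^{1+\alpha}}\,dh,\quad c_\alpha=\frac\alpha{\Gamma(1-\alpha)}\quad(0<\alpha<1),\qquad\mathbb D^1=\partial_t .
$$

If $u$ is extended by $u(0)$ to $t<0$, then $\mathbb D^\alpha u=\partial_t^\alpha u$ for $t>0$. With $A=(-\Delta)^\sigma$, we consider

$$
\mathbb D^\alpha u+Au=u^p\quad\text{in }G\times\mathbb R\tag{2.4}
$$

in either of two settings:

- $\sigma=1$, $d\ge1$, and $G$ is $\mathbb R^d$ or the half-space $\{x_d>0\}$;
- $0<\sigma<1$, $d\ge2$, and $G=\mathbb R^d$.

A *bounded solution* of (2.4) is a bounded continuous function $u\ge0$ on $\mathbb R^d\times\mathbb R$ that vanishes for $x\notin G$ and satisfies (2.4) in the sense of distributions. Bounded solutions in $G\times(-\infty,\theta)$ are defined in the same way.

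**Theorem 2.3** *Let $0<\alpha\le1$ and $1<p<p_S(\sigma)$. Then the only bounded solution of (2.4) is $u=0$.*

**Remark 2.2** The exponent is optimal for $G=\mathbb R^d$. Indeed, for $p=p_S(\sigma)<\infty$, a multiple of $(1+|x|^2)^{\sigma-d/2}$ is a stationary solution. The case $\alpha=\sigma=1$ is Quittner's theorem [17], which we do not use and for which we obtain a short proof. The case $\alpha=1$, $\sigma<1$ is the fractional heat equation.

## 3 Proofs of Main Results

Throughout, $C$ denotes constants independent of the solution under consideration. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $w(x)=\langle x\rangle^{-d-2\sigma}$.

### 3.1 An integral inequality for the stationary operator

We use the following known result. For $\sigma=1$ it is due to Gidas & Spruck [7, 8]; see also [18, Theorems 8.1 and 8.2]. For $\sigma<1$, see Chen, Li & Li [24].

**Lemma 3.1** *Let $1<p<p_S(\sigma)$. If $v\ge0$ is a bounded classical solution of $Av=v^p$ in $G$ that vanishes on $\partial G$, then $v=0$.*

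The next lemma is a quantitative form of this statement for functions that need not be solutions.

**Lemma 3.2** *Let $1<p<p_S(\sigma)$, $r>1$ and $\gamma=pr$, and assume*

$$
\kappa:=\frac{2\sigma\gamma}{p-1}-d>0 .
$$

*Let $v\ge0$ be bounded and continuous on $\mathbb R^d$ and vanish outside $G$. If $f:=v^p-Av$ is bounded in $G$, then*

$$
\int_Gw\,v^\gamma\,dx\le C\left(1+\int_Gw\,|f|^r\,dx\right),\tag{3.1}
$$

*where $C$ depends only on $d,\sigma,p,r$.*

*Proof.* Set $f=0$ outside $G$. We use dyadic cubes $Q$ of side $\ell(Q)\le1$, and $KQ$ denotes the concentric cube of side $K\ell(Q)$. Call $Q$ *heavy* if

$$
\int_Qv^\gamma\,dx\ge\ell(Q)^{-\kappa}.
$$

Since $\kappa>0$, every ancestor of side at most $1$ of a heavy cube is heavy. Since $v$ is bounded, sufficiently small cubes are not heavy. Call a heavy cube $Q$ *$K$-terminal* if no heavy cube of side $\ell(Q)/2$ meets $2KQ$.

**Step 1.** We claim that there is $K\ge1$, independent of $v$, such that

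$$
\int_{KQ}|f|^r\,dx\ge K^{-1}\ell(Q)^{-\kappa}\quad\text{for every $K$-terminal cube }Q.\tag{3.2}
$$

Otherwise, for every $K=k\in\mathbb N$ there are a function $v$ and a $k$-terminal cube that violate (3.2). Let $x_Q$ be the center and $\ell$ the side of this cube, and put $v_k(y)=\ell^{2\sigma/(p-1)}v(x_Q+\ell y)$. Let $Q_1$ be the unit cube centered at $0$. Then $Av_k=v_k^p-f_k$ in the rescaled domain, and

$$
\int_{Q_1}v_k^\gamma\ge1,\qquad\int_{z+Q_1}v_k^\gamma\le C\quad(z\in kQ_1),\qquad\int_{kQ_1}|f_k|^r\le\frac1k.\tag{3.3}
$$

In particular, $Av_k$ is locally bounded in $L^r$. Note also that $\kappa>0$ is equivalent to

$$
\frac1r-\frac1\gamma<\frac{2\sigma}d.\tag{3.4}
$$

*Let $\sigma=1$.* If $G$ is the half-space, the distance from $0$ to the rescaled boundary is a half-integer. Along a subsequence it is constant or tends to infinity. By the interior and boundary $W^{2,r}$ estimates and (3.4), a subsequence of $v_k$ converges in $L^\gamma_{\rm loc}$. The limit $v_\infty$ solves $Av_\infty=v_\infty^p$ in $\mathbb R^d$, or in a half-space with zero boundary values.

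*Let $\sigma<1$.* Take a nonzero $0\le\varphi\in C_c^\infty(B_1)$. Then $A\varphi$ is bounded, and $A\varphi\le-C^{-1}w$ outside $B_2$. Since $\int v_kA\varphi\ge-C$ and $v_k\ge0$, we obtain

$$
\int wv_k\,dy\le C .
$$

Fix a ball $B_R$, and split $v_k$ into the Riesz potential of $1_{B_R}Av_k$ and a remainder. By (3.4), the potentials are precompact in $L^\gamma(B_R)$. The remainders are $\sigma$-harmonic in $B_R$ and bounded in $L^1(w\,dy)$, hence bounded in $C^1(B_{R/2})$.

Thus a subsequence converges in $L^\gamma_{\rm loc}$ to some $v_\infty$. We may also assume that the measures $wv_k\,dy$ converge weakly on the one-point compactification of $\mathbb R^d$. For any test function $\varphi$, the quotient $A\varphi/w$ tends at infinity to a fixed negative multiple of $\int\varphi$. Hence

$$
Av_\infty=v_\infty^p+\nu\quad\text{with a constant }\nu\ge0 .
$$

By (3.3), $v_\infty$ is uniformly locally in $L^\gamma$. Testing with $\varphi(\cdot/R)$, $\varphi\ge0$, gives $\nu R^d\le CR^{d-2\sigma}$ for large $R$. Therefore $\nu=0$.

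In both cases, $v_\infty$ is a nonzero nonnegative solution that is uniformly locally in $L^\gamma$. We now apply the same local estimates to $v_\infty$ repeatedly. By (3.4), each application lowers the reciprocal of the integrability exponent by at least a fixed amount. Hence $v_\infty$ is bounded, and then classical. This contradicts Lemma 3.1 and proves (3.2).

**Step 2.** Fix this $K$ and a dyadic cube $Q_0$ of side $1$. If $Q_0$ is heavy, it is a finite disjoint union of non-heavy cubes with heavy parents. So, whether or not $Q_0$ is heavy,

$$
\int_{Q_0}v^\gamma\le1+2^{d+\kappa}\sum_{Q\subset Q_0\text{ heavy}}\ell(Q)^{-\kappa}.\tag{3.5}
$$

If a heavy cube $Q$ is not terminal, move to a heavy cube of half its side that meets $2KQ$, and repeat. The process stops at a terminal cube $Q^*$. In the maximum norm, the center of $Q^*$ is within $4K\ell(Q)$ of the center of $Q$.

For given $Q^*$ and $n\ge0$, at most $(8K+1)^d$ cubes of side $2^n\ell(Q^*)$ can therefore lead to $Q^*$. Since $\sum_n2^{-n\kappa}<\infty$, (3.2) gives

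$$
\sum_{Q\subset Q_0\text{ heavy}}\ell(Q)^{-\kappa}\le C\sum_{Q^*}\ell(Q^*)^{-\kappa}\le C\sum_{Q^*}\int_{KQ^*}|f|^r .
$$

The sums on the right run over terminal cubes with $KQ^*\subset10KQ_0$.

The cubes $KQ^*$ have bounded overlap. To see this, let $Q$ and $Q'$ be terminal with $\ell(Q')<\ell(Q)$, and suppose that $KQ$ meets $KQ'$. Then the ancestor of $Q'$ of side $\ell(Q)/2$ is heavy and meets $2KQ$, which is impossible. So only cubes of equal side can overlap.

Together with (3.5), this yields

$$
\int_{Q_0}v^\gamma\le C\left(1+\int_{10KQ_0}|f|^r\right).
$$

The values of $w$ on $10KQ_0$ are comparable, and $w$ is integrable. We multiply by the value of $w$ at the center of $Q_0$ and sum over $Q_0$ to obtain (3.1). $\square$

### 3.2 Proof of Theorem 2.3

We begin with the regularity needed for the energy identities.

**Lemma 3.3** *Let $u$ be a bounded solution of (2.4) in $G\times(-\infty,\theta)$, where $\theta\le\infty$. Then $u_t$ is bounded and continuous, and the equation holds for every $t<\theta$. If $\sigma=1$, then $\nabla u$ and $\nabla u_t$ are bounded. If $\sigma<1$, then $u$ and $u_t$ are uniformly Hölder continuous in $x$ with an exponent larger than $\sigma$.*

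*Proof.* If $G$ is the half-space, we extend $u$ oddly. In all cases,

$$
(\mathbb D^\alpha+A+1)u=g:=u+|u|^{p-1}u\quad\text{in }\mathbb R^d\times(-\infty,\theta).
$$

Let $H_\rho(x)$ be the kernel of $e^{-\rho A}$. Let $\pi_\rho$ be the probability measure on $[0,\infty)$ with Laplace transform $e^{-\rho s^\alpha}$. Convolution with $H_\rho\otimes\pi_\rho$ is the semigroup generated by $-(\mathbb D^\alpha+A)$. Applying it to mollifications of $u$, we get

$$
u=\mathcal K*g,\qquad\mathcal K=\int_0^\infty e^{-\rho}H_\rho\otimes\pi_\rho\,d\rho\in L^1(\mathbb R^{d+1}).
$$

We have $\|\delta_h\mathcal K\|_{L^1}\le Ch^{\alpha/2}$. For $\alpha<1$ this follows from $\|\pi_\rho'\|_{L^1}=C\rho^{-1/\alpha}$, and for $\alpha=1$ from $\|\partial_\rho H_\rho\|_{L^1}=C/\rho$.

Put $\omega(h)=\sup|\delta_hu|$. Since $2\delta_hu=\delta_{2h}u+(\delta_h\mathcal K)*(\delta_hg)$,

$$
2\omega(h)\le\omega(2h)+C_uh^{\alpha/2}\omega(h),
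$$

where $C_u$ depends on $\sup u$. Iteration over dyadic scales shows that $\omega(h)/h$ is bounded. Hence $g_t$ is bounded, and $u_t=\mathcal K*g_t$ is bounded and continuous.

Finally, $\|\nabla H_\rho\|_{L^1}=C\rho^{-1/(2\sigma)}$. This gives $\nabla\mathcal K\in L^1$ if $\sigma=1$. If $\sigma<1$, it gives $\|\mathcal K(\cdot+z,\cdot)-\mathcal K\|_{L^1}\le C|z|^{\sigma'}$ for every $\sigma'<\min\{2\sigma,1\}$. The assertions on regularity in $x$ follow. $\square$

For the rest of this subsection, $u$ is a bounded solution of (2.4) for all $t\in\mathbb R$. Set

$$
W(x,t)=w(x)\langle t\rangle^{-1-\alpha},\qquad[z]=\int_{\mathbb R}\int_GWz\,dx\,dt .
$$

Then $|W_t|\le CW$, and the values of $W$ at times differing by at most $2$ are comparable. Moreover,

$$
\int_1^\infty W(x,t+h)\,h^{-1-\alpha}\,dh\le CW(x,t).\tag{3.6}
$$

Moving $\mathbb D^\alpha$ onto $W$, we obtain from these properties

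$$
\big|[\mathbb D^\alpha z]\big|\le C\big[|z|\big]\tag{3.7}
$$

whenever $z$ and $z_t$ are bounded.

For the spatial part, put $\mathcal E(v,z)=\nabla v\cdot\nabla z$ if $\sigma=1$. If $\sigma<1$, put

$$
\mathcal E(v,z)(x)=\frac{c_{d,\sigma}}2\int_{\mathbb R^d}\frac{(v(x)-v(y))(z(x)-z(y))}{|x-y|^{d+2\sigma}}\,dy,
$$

where $c_{d,\sigma}$ is the normalizing constant of $A$. Write $\mathcal E(v)=\mathcal E(v,v)$ and $\mathcal Fv=\mathcal E(v,w)/w$. Let $v,z$ have the spatial regularity in Lemma 3.3 and vanish on $\partial G$, and let $Av$ be bounded. Then

$$
\int_Gwz\,Av=\int_Gw\,\mathcal E(v,z)+\int_Gwz\,\mathcal Fv,\qquad\int_Gw(\mathcal Fv)^2\le C\int_Gw\big(\mathcal E(v)+v^2\big).\tag{3.8}
$$

The identity is an integration by parts. The inequality is clear for $\sigma=1$.

For $\sigma<1$, the region $|x-y|<1$ contributes at most $C\mathcal E(v)^{1/2}$ to $|\mathcal Fv|$, because $|w(x)-w(y)|\le Cw(x)|x-y|$ there. For the other region, we use the symmetric kernel

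$$
k(x,y)=(w(x)+w(y))\,|x-y|^{-d-2\sigma}\,1_{\{|x-y|\ge1\}},\qquad\int k(x,y)\,dy\le Cw(x).
$$

By the Cauchy–Schwarz inequality, its contribution to $\int w(\mathcal Fv)^2$ is at most

$$
C\iint k(x,y)\big(v(x)^2+v(y)^2\big)\,dx\,dy\le C\int wv^2 .
$$

This proves (3.8).

For $\alpha<1$ we introduce the stored energy and the dissipation of the memory, in the spirit of Dafermos [4]:

$$
\mathcal H(v)=\frac{c_\alpha}2\int_0^\infty\frac{(\delta_hv)^2}{h^{1+\alpha}}\,dh,\qquad\mathcal G(v)=\frac{(1+\alpha)c_\alpha}2\int_0^\infty\frac{(\delta_hv)^2}{h^{2+\alpha}}\,dh .
$$

For $\alpha=1$ we put $\mathcal H(v)=0$ and $\mathcal G(v)=v_t^2$. Then

$$
v\,\mathbb D^\alpha v=\tfrac12\mathbb D^\alpha(v^2)+\mathcal H(v),\qquad v_t\,\mathbb D^\alpha v=\partial_t\mathcal H(v)+\mathcal G(v).\tag{3.9}
$$

The first identity is algebraic. The second follows from $v_t\,\delta_hv=\frac12(\partial_t+\partial_h)(\delta_hv)^2$ and an integration by parts in $h$.

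We now fix the exponents

$$
\gamma=p+1+\frac{p-1}\alpha,\qquad r=\frac\gamma p>1,\qquad\gamma'=\max\Big\{r,\ p+1+\frac{p-1}{2\alpha}\Big\}<\gamma,
$$

and put $Y=[1+u^{\gamma'}]$. By Lemma 3.3, all weighted integrals below are finite.

**Lemma 3.4** *We have $[\mathcal G(u)]\le CY$.*

*Proof.* If $\mathbb D^\alpha v+Av=g$, we multiply by $Wv$ and use (3.7)–(3.9) to get

$$
\big[\mathcal H(v)+\mathcal E(v)+(\mathcal Fv)^2\big]\le C\big[v^2+|gv|\big].
$$

We apply this to $v=u$ and to $v=\delta_hu$. With $\mu_h=1+u+u(\cdot,\cdot-h)$, we obtain

$$
\big[\mathcal H(u)+\mathcal E(u)+(\mathcal Fu)^2\big]\le CY,\qquad\big[(\delta_h\mathcal Fu)^2\big]\le C\big[\mu_h^{p-1}(\delta_hu)^2\big].\tag{3.10}
$$

Next we multiply (2.4) by $Wu_t$. By (3.8) and (3.9),

$$
[\mathcal G(u)]=\iint W_t\left(\mathcal H(u)+\frac12\mathcal E(u)-\frac{u^{p+1}}{p+1}\right)dx\,dt-[u_t\,\mathcal Fu].
$$

Hence

$$
[\mathcal G(u)]\le CY+\big|[u_t\,\mathcal Fu]\big|.\tag{3.11}
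$$

If $\alpha=1$, the Cauchy–Schwarz inequality and (3.10) finish the proof.

Let $\alpha<1$. Put $\psi=W^{1/2}$, $Z_1=\psi u$ and $Z_2=\psi\,\mathcal Fu$. For $0<b<1$, the norm of $H^b(\mathbb R;L^2(G))$ is equivalent to the one given by

$$
\|Z\|_b^2=\|Z\|_{L^2}^2+\int_0^1\|\delta_hZ\|_{L^2}^2\,h^{-1-2b}\,dh .
$$

Since $|\psi_t|\le C\psi$, Plancherel's theorem in $t$ and (3.10) give

$$
\big|[u_t\,\mathcal Fu]\big|\le\left|\iint(\partial_tZ_1)Z_2\right|+CY\le C\|Z_1\|_{\frac{1+\alpha}2}\|Z_2\|_{\frac{1-\alpha}2}+CY.\tag{3.12}
$$

For $h\le1$ we have $|\delta_h(\psi z)|\le C\psi(|\delta_hz|+h|z|)$. Therefore, by (3.10),

$$
\|Z_1\|_{\frac{1+\alpha}2}^2\le C[\mathcal G(u)]+CY,\qquad\|Z_2\|_{\frac{1-\alpha}2}^2\le CY+C\int_0^1\big[\mu_h^{p-1}(\delta_hu)^2\big]h^{\alpha-2}\,dh .
$$

For every $\varepsilon>0$, we have the pointwise inequality

$$
\mu_h^{p-1}(\delta_hu)^2h^{\alpha-2}\le\varepsilon(\delta_hu)^2h^{-2-\alpha}+\varepsilon^{-\frac1{2\alpha}}\mu_h^{\gamma'}h^{\alpha-1}.
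$$

Indeed, the first term on the right suffices if $\mu_h^{p-1}h^{2\alpha}\le\varepsilon$. Otherwise we use $h^{-1}<(\mu_h^{p-1}/\varepsilon)^{1/(2\alpha)}$ and $|\delta_hu|\le\mu_h$.

Since $[\mu_h^{\gamma'}]\le CY$ for $h\le1$, it follows that

$$
\|Z_2\|_{\frac{1-\alpha}2}^2\le C\varepsilon[\mathcal G(u)]+C_\varepsilon Y .
$$

We insert these bounds into (3.12) and (3.11). For small $\varepsilon$, the terms containing $[\mathcal G(u)]$ are absorbed by the left-hand side. $\square$

**Lemma 3.5** *For every $\varepsilon>0$,*

$$
\big[|\mathbb D^\alpha u|^r\big]\le\varepsilon[u^\gamma]+C_\varepsilon\big([\mathcal G(u)]+Y\big).
$$

*Proof.* If $\alpha=1$, then $r=2$ and $|\mathbb D^1u|^r=\mathcal G(u)$.

For $\alpha<1$ we use the splitting argument of Hedberg [11]. Put

$$
Z=1+\mathcal G(u),\qquad u^*(t)=\sup_{0<\ell\le1}\frac1\ell\int_0^\ell u(t-h)\,dh,\qquad\bar u(t)=\int_1^\infty\frac{u(t-h)}{h^{1+\alpha}}\,dh .
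$$

We split the integral defining $\mathbb D^\alpha u$ at $h=\ell\le1$ and apply the Cauchy–Schwarz inequality on $(0,\ell)$. This gives

$$
|\mathbb D^\alpha u|\le C\left(\ell^{\frac{1-\alpha}2}Z^{\frac12}+\ell^{-\alpha}u^*+\bar u\right).
$$

At each point we choose $\ell=Z^{-(p-1)/(\alpha\gamma)}$. By the definition of $\gamma$,

$$
|\mathbb D^\alpha u|\le C\left(Z^{\frac p\gamma}+Z^{\frac{p-1}\gamma}u^*+\bar u\right).
$$

Young's inequality now yields

$$
|\mathbb D^\alpha u|^r\le\varepsilon(u^*)^\gamma+C_\varepsilon Z+C\bar u^{\,r}.
$$

The Hardy–Littlewood maximal theorem on time intervals of bounded length gives $[(u^*)^\gamma]\le C[u^\gamma]$. Jensen's inequality and (3.6) give $[\bar u^{\,r}]\le C[u^r]\le CY$. $\square$

*Proof of Theorem 2.3.* The assumption $p<p_S(\sigma)$ means that

$$
\kappa_0:=\frac{2\sigma(p+1)}{p-1}-d>0 .
$$

For our choice of $\gamma$, we have $\kappa=\kappa_0+2\sigma/\alpha>0$. We may therefore apply Lemma 3.2 at each time to $v=u(\cdot,t)$, with $f=\mathbb D^\alpha u(\cdot,t)$. Integrating in time and using Lemmas 3.5 and 3.4, we find

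$$
[u^\gamma]\le C\left(1+\big[|\mathbb D^\alpha u|^r\big]\right)\le\tfrac12[u^\gamma]+C\big[1+u^{\gamma'}\big].
$$

Since $\gamma'<\gamma$, it follows that

$$
[u^\gamma]\le C\tag{3.13}
$$

with one constant for *all* bounded solutions.

For $R>0$, the function $R^{2\sigma/(p-1)}u(Rx,R^{2\sigma/\alpha}t)$ is again a bounded solution. Applying (3.13) to it gives

$$
\int_{|t|<R^{2\sigma/\alpha}}\int_{|x|<R}u^\gamma\,dx\,dt\le CR^{\,d+\frac{2\sigma}\alpha-\frac{2\sigma\gamma}{p-1}}=CR^{-\kappa_0}.
$$

Letting $R\to\infty$, we conclude that $u=0$. $\square$

### 3.3 Proofs of Theorem 2.1 and Corollary 2.2

From now on $\sigma=1$ and $\alpha=\alpha_1$. We first construct solution operators by the Laplace transform, keeping track of a large parameter $\Lambda$.

By Stewart's theorem ([21]; see also [15, Section 3.1.5]), $\mathcal D(L)$ is dense in $X_0$. Moreover, if $\operatorname{Re}\lambda$ is sufficiently large, then $\lambda q_1-L:\mathcal D(L)\to X$ is bijective and

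$$
|\lambda|\,\|v\|+|\lambda|^{1/2}\|\nabla v\|\le C\|(\lambda q_1-L)v\| .
$$

Fix $\vartheta\in(\pi/2,\pi)$ with $\alpha\vartheta<\pi/2$. Put $\Sigma=\{|\arg s|\le\vartheta\}\cup\{0\}$ and $\Phi(s)=\sum_jq_js^{\alpha_j}$.

We take $\lambda=s^\alpha+\Lambda$ and treat the terms with $j\ge2$ by a Neumann series. For all $\Lambda\ge\Lambda_0$ and $s\in\Sigma$, with $\Lambda_0\geq 1$ large, the operator $\mathcal R(s)=(\Phi(s)+\Lambda q_1-L)^{-1}$ then exists and satisfies

$$
\|\mathcal R(s)\|\le\frac C{\Lambda+|s|^\alpha},\qquad\|\nabla\mathcal R(s)\|\le\frac C{(\Lambda+|s|^\alpha)^{1/2}}.\tag{3.14}
$$

Let $\mathcal C_t$ be the boundary of $\Sigma\setminus\{|s|<1/t\}$, oriented upward, and define

$$
E(t)=\frac1{2\pi i}\int_{\mathcal C_t}e^{st}\mathcal R(s)\,ds,\qquad S(t)=\frac1{2\pi i}\int_{\mathcal C_t}e^{st}\mathcal R(s)\Phi(s)\,\frac{ds}s .
$$

**Lemma 3.6** *Let $\Lambda\ge\Lambda_0$ and $\tau=\Lambda^{-1/\alpha}$. The operators $E(t)$ and $S(t)$ preserve nonnegativity. With $C$ independent of $\Lambda$,*

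$$
\|E(t)\|+t\|E'(t)\|\le Ct^{\alpha-1},\qquad\|S(t)\|+t\|S'(t)\|\le C,
$$

$$
\int_0^\infty\|\nabla E(t)\|\,dt\le C\Lambda^{-1/2},\qquad\|\nabla S(t)\|\le C\Lambda^{1/2}\quad(t\ge\tau).
$$

*A nonnegative function $u\in C([0,T);X_0)$ solves (1.1) if and only if*

$$
u(t)=S(t)a+\int_0^tE(t-s)\big(\Lambda q_1u(s)+u(s)^p\big)\,ds.\tag{3.15}
$$

*Proof.* We have $\|\Phi(s)\|\le C\Lambda(|\tau s|^{\alpha_m}+|\tau s|^\alpha)$. With (3.14), direct estimation of the contour integrals gives the pointwise bounds, as well as $\|\nabla E(t)\|\le Ct^{\alpha/2-1}$.

For $t\ge\tau$, we replace $\mathcal R(s)$ in the integral for $E(t)$ by

$$
\mathcal R(s)-\mathcal R(0)=-\mathcal R(0)\Phi(s)\mathcal R(s).
$$

This does not change the integral, and it gives $\|\nabla E(t)\|\le C\Lambda^{-1/2}\tau^{-1}(t/\tau)^{-1-\alpha_m}$. The integral bound follows.

We may assume $\Lambda_0q_1>c$. Then $\mathcal R(s)\ge0$ for real $s>0$ by the maximum principle. Both $\Phi'$ and $\Phi(s)/s$ are completely monotone, and $\mathcal R'=-\mathcal R\Phi'\mathcal R$. By induction, $\mathcal R(s)$ and $\mathcal R(s)\Phi(s)/s$ are completely monotone in the order of positive operators. The Post–Widder inversion formula gives $E(t)\ge0$ and $S(t)\ge0$.

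For $a\in\mathcal D(L)$ we have $S(t)a=a-\int_0^tE(s)(\Lambda q_1-L)a\,ds$. By density, $S(t)a\to a$ as $t\to0$ for all $a\in X_0$.

Let $g$ be bounded and continuous with values in $X$. The function $v=Sa+E*g$ has the Laplace transform $\mathcal R(s)(\Phi(s)a/s+\widehat g(s))$. Since $L$ is closed, $v$ solves

$$
\sum_jq_j\partial_t^{\alpha_j}v+\Lambda q_1v=Lv+g,\qquad v(0)=a,
$$

in the integrated sense of (2.1); see [1, Proposition 1.7.6].

To prove uniqueness, let $v$ be a solution on $[0,T']$ with zero data. Then $z(t)=\int_0^{\min\{t,T'\}}v\,ds$ solves the same equation on $[0,\infty)$, with zero initial value and a bounded source $\widetilde g$ that vanishes on $[0,T']$. The Laplace transform gives $z=E*\widetilde g$, so $z=0$ on $[0,T']$. The equivalence with (3.15) follows. $\square$

The contraction principle applied to (3.15) gives a unique nonnegative solution, which can be continued as long as it stays bounded. Gronwall's inequality for weakly singular kernels [12, Lemma 7.1.1] gives continuous dependence on $a$ on compact subintervals of $[0,T(a))$. Together with the positivity of $E$ and $S$, it also shows that $u$ is nondecreasing in $a$.

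We use (3.15) with $\Lambda$ adapted to the size of $u$. Suppose that

$$
u\le C_1N\ \text{ on }\Omega\times[0,t^*],\qquad\Lambda=N^{p-1}\ge\Lambda_0,\qquad\tau=N^{-1/\beta}.
$$

Then $\|\Lambda q_1u+u^p\|\le C\Lambda\|u\|$. Lemma 3.6 also gives $\int_0^\infty\|E(t+h)-E(t)\|\,dt\le Ch^\alpha$. Hence, for $\tau\le t\le t+h\le t^*$,

$$
\|\nabla u(t)\|\le CN\tau^{-\alpha/2},\qquad\|u(t+h)-u(t)\|\le CN(h/\tau)^\alpha.\tag{3.16}
$$

Moreover, Gronwall's inequality gives

$$
\|u(t)\|\le C\|a\|\,e^{Ct/\tau},\qquad0\le t\le t^*.\tag{3.17}
$$

The constants in (3.16) and (3.17) depend on $C_1$ but not on $N$.

**Lemma 3.7** *Let $u_k$ be solutions of (1.1), extended by zero for $x\notin\Omega$. Let $x_k\in\Omega$, $N_k\to\infty$ and $\tau_k=N_k^{-1/\beta}$. Suppose that $t_k/\tau_k\to\infty$, that $\theta_k\to\theta\in(0,\infty]$, and that $u_k\le C_1N_k$ on $\Omega\times[0,t_k+\theta_k\tau_k]$. Then a subsequence of*

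$$
U_k(x,t)=N_k^{-1}u_k\big(x_k+\tau_k^{\alpha/2}x,\ t_k+\tau_kt\big)
$$

*converges locally uniformly in $\mathbb R^d\times(-\infty,\theta)$ to a function $U$. After an affine change of $x$ and a dilation of $t$, this limit is a bounded solution of (2.4), with $\sigma=1$, on the corresponding time interval.*

*Proof.* By (3.16), the functions $U_k$ are locally uniformly Lipschitz in $x$ and Hölder continuous in $t$. We pass to a subsequence along which $U_k\to U$ and $x_k\to x_0$. We may also assume that the rescaled domains converge to $\mathbb R^d$ or to a half-space. Then $U$ vanishes outside the limit domain.

Extend $u_k$ by its initial value to negative times. In the rescaled domain, with coefficients evaluated at $x_k+\tau_k^{\alpha/2}x$,

$$
\sum_{j=1}^m\tau_k^{\alpha-\alpha_j}q_j\,\mathbb D^{\alpha_j}U_k=\operatorname{div}(D\nabla U_k)+\tau_k^{\alpha/2}B\cdot\nabla U_k+\tau_k^\alpha cU_k+U_k^p .
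$$

The adjoint of $\mathbb D^{\alpha_j}$ maps test functions into $L^1$, and $0\le U_k\le C_1$ throughout the past. Hence the time derivatives pass to the limit by dominated convergence. The gradients converge weakly. We obtain

$$
q_1(x_0)\,\mathbb D^\alpha U=\operatorname{div}(D(x_0)\nabla U)+U^p,
$$

and the change of variables normalizes the constant coefficients. $\square$

*Proof of Theorem 2.1.* Write $M(t)=\max_{0\le s\le t}\|u(s)\|$.

(a) We use the doubling argument of [16], applied to $M$ so that the whole history stays under control. If (2.2) fails, there are solutions $u_k$ and times $s_k<T_k$ such that

$$
M_k(s_k)\ge k\left(1+\|a_k\|+(T_k-s_k)^{-\beta}\right).
$$

Put $\theta_k=\frac12(1-2^{-1/\beta})k^{1/\beta}$. Starting from $s=s_k$, we replace $s$ by $s^+=s+\theta_kM_k(s)^{-1/\beta}$ as long as $M_k(s^+)>2M_k(s)$.

The increments decrease geometrically. Their sum is at most $\frac12k^{1/\beta}M_k(s_k)^{-1/\beta}$, which is finite and does not exceed $\frac12(T_k-s_k)$. Since $M_k$ is bounded on compact subintervals of $[0,T_k)$, the process stops at some $s$.

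Let $N_k=M_k(s)$, and choose $(x_k,t_k)$ with $t_k\le s$ and $u_k(x_k,t_k)=N_k$. Then

$$
N_k\ge k(1+\|a_k\|),\qquad u_k\le2N_k\ \text{ on }\Omega\times[0,t_k+\theta_k\tau_k].
$$

By (3.17), $t_k/\tau_k\to\infty$. Lemma 3.7 with $\theta=\infty$ now produces a bounded solution of (2.4) for all times that takes the value $1$. This contradicts Theorem 2.3.

(b) The upper bound follows from (a). For the lower bound, let $t$ be so close to $T$ that $N=M(t)$ satisfies $N^{p-1}\ge\Lambda_0$ and $\tau=N^{-1/\beta}\le t$. Let $t^*\in(t,T)$ be the first time at which $\|u(t^*)\|=2N$. By (3.16),

$$
N\le\|u(t^*)-u(t)\|\le CN\big((T-t)/\tau\big)^\alpha .
$$

Thus there is $c_1>0$, independent of $u$, such that

$$
M(t)\ge c_1(T-t)^{-\beta}\quad\text{for $t$ near }T.\tag{3.18}
$$

It remains to replace $M(t)$ by $\|u(t)\|$. Suppose that there are solutions $u_k$ with $T_k<\infty$ for which the lower limit in (2.3) is less than $1/k$. Choose $t_k$ so close to $T_k$ that, with $\tau_k=T_k-t_k$ and $N_k=\tau_k^{-\beta}$,

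$$
\|u_k(t_k)\|\le\frac{N_k}k,\qquad N_k\ge k(1+\|a_k\|),\qquad t_k\ge k\tau_k,\qquad M_k(t_k)\ge c_1N_k .
$$

By (a),

$$
\|u_k(t)\|\le C\big(N_k/k+(T_k-t)^{-\beta}\big).
$$

Hence, for large $k$, the maximum $M_k(t_k)$ is attained at a point $(x_k,t_k')$ with $0\le t_k-t_k'\le C\tau_k$. The same bound shows that Lemma 3.7 applies with $\theta=1/2$.

The limit satisfies $U(\cdot,0)=0$ and $U(0,t_0)\ge c_1$ for some $t_0\le0$. By Lemma 3.3, its equation holds at $t=0$, where it reduces to

$$
\int_0^\infty U(x,-h)\,h^{-1-\alpha}\,dh=0 .
$$

Since $U$ is continuous and nonnegative, it vanishes for all $t\le0$. This is a contradiction. $\square$

*Proof of Corollary 2.2.* (a) Let $a_k\to a$. Continuous dependence gives $\liminf T(a_k)\ge T(a)$.

Suppose that $T(a)<\infty$ and that $T(a_k)\ge T(a)+\varepsilon$ along a subsequence, for some $\varepsilon>0$. By (2.2), the corresponding solutions are uniformly bounded on $[0,T(a)]$. Then the limit solution is bounded on $[0,T(a))$, which is impossible.

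(b) By monotonicity and (a), the set of $\lambda\ge0$ with $T(\lambda\phi)=\infty$ is a closed interval containing $0$. For such $\lambda$, formula (3.15) with $\Lambda=\Lambda_0$ gives

$$
u\ge\lambda S\phi,\qquad\text{hence}\qquad u\ge\lambda^p\,E*(S\phi)^p .
$$

The function $E*(S\phi)^p$ is nonnegative, and it is not identically zero because $\mathcal R(s)$ is injective. Thus (2.2) gives $\lambda^p\le C_\phi(1+\lambda)$, so the interval is bounded. Theorem 2.1 gives the remaining assertions. $\square$

## 4 Concluding Remarks

For the non-symmetric multi-term model with a subcritical source, every nonnegative solution either stays bounded or blows up at the rate dictated by the highest order. The proof needs neither convexity of $\Omega$ nor an energy structure for (1.1) itself. Energy identities enter only for the limit equation (2.4).

The nonlinear information comes from Lemma 3.2, which contains no time variable and uses only the absence of stationary solutions. This is why one argument covers classical, time-fractional and space-fractional diffusion, each up to its Sobolev exponent.

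Several questions remain open. Our constants are obtained by compactness and are not explicit, and we do not identify the blow-up profile or the limit of $(T-t)^\beta\|u(t)\|$. Nonnegativity is essential to the method, because Lemma 3.1 fails for sign-changing solutions. For $p\ge p_S(1)$ the Liouville theorem fails in $\mathbb R^d$, and we have not determined whether (1.1) then has solutions that blow up faster than in (2.3).
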